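# Local PageRank on Directed Graphs in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forward and reverse push are the basic local algorithms for Personalized PageRank (PPR). Their running times scale with 1/α, where α is the teleport probability. Recent work removed this factor for forward push on unweighted undirected graphs. We remove the polynomial dependence on 1/α for both primitives on every weighted directed graph. This follows from a general theorem: every linear complementarity problem with a nonsingular M-matrix, symmetric or not, can be solved to high accuracy in time almost linear in the volume of the support of its solution, with subpolynomial dependence on the conditioning. As consequences we obtain an algorithm for PPR vectors that is almost optimal on every instance among zero-error algorithms, the optimal dependence on α for single-pair PPR on Eulerian digraphs, and an almost-linear-time algorithm for optimal stopping of arbitrary Markov chains.

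## 1. Introduction

Let $W$ be the transition matrix of a weighted directed graph. A walk from $s$ terminates with probability $\alpha$ before each step, and $\pi_s(t)=\alpha\sum_{i\ge0}(1-\alpha)^iW^i(s,t)$ is the probability that it ends at $t$. Degrees count edges, regardless of their weights.

Local PageRank algorithms compute one of two kinds of pairs $(p,\rho)$ of nonnegative vectors.

* A **forward pair** for $s$ satisfies $\pi_s=p+\sum_v\rho(v)\pi_v$. It has precision $\theta$ if $\rho(v)\le\theta\, d^{\rm out}(v)$ for all $v$ [2].
* A **reverse pair** for $t$ satisfies $\pi_s(t)=p(s)+\sum_v\pi_s(v)\rho(v)$ for all $s$. It has precision $\theta$ if $\rho(v)\le\theta$ for all $v$ [3].

Lofgren's thesis [1] combines these pairs with random walks. It estimates a value $\pi_s(t)\ge\delta$ to relative error $\varepsilon$ in time $O(\sqrt{d/\delta}/(\alpha\varepsilon))$. Here $d$ is the average degree when the target is random, or the degree of $t$ when the graph is undirected.

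### Previous results

For constant $\alpha$, Bertram, Jensen, Thorup, Wang and Yan have settled the complexity of single-pair estimation [4, 5]. Long walks, which local clustering needs, correspond to small $\alpha$. Fountoulakis and Yang [6] asked whether the factor $1/\alpha$ in local PageRank computation can be improved. The known bounds for a forward pair of precision $\theta$ are as follows.

| Source | Graphs | Time |
|---|---|---|
| Push method of Andersen, Chung and Lang [2] | directed | $O(1/(\alpha\theta))$ |
| Wei and Yang [7] | undirected | $\tilde O(1/\theta^2)$ |
| Cui, Wei and Yang [8]; Zhou [9] | undirected | $\tilde O(1/(\sqrt\alpha\,\theta))$ |
| Li, Xu, Yang and Zhou [10], with idealized linear solves | unweighted undirected | $\theta^{-1-o(1)}$ |

For the high-accuracy version, $\ell_1$-regularized PageRank, Zhou [9] obtains $\tilde O(\mathrm{vol}(S^*)\min\{|S^*|,\alpha^{-1/2}\})$, where $S^*$ is the optimal support. Chen, Peng and Wang [12] solve the corresponding undirected problem in time nearly linear in the size of the whole graph.

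On directed graphs we know of only two earlier approaches. One is the push method. The other is the active-set method [11, 7] run with a directed linear solver, which takes quadratic time.

### The main theorem

Let $P\in\mathbb R_{\ge0}^{V\times V}$ have spectral radius less than 1. Put $M=I-P$ and $G=M^{-1}=\sum_iP^i$. Every nonsingular M-matrix is a positive multiple of such an $M$. We are given a bound $\kappa\ge\max_{u,v}G(u,v)$. For PageRank, $\kappa=1/\alpha$.

Vectors are rows unless stated otherwise, inequalities are entrywise, and $y^+=\max(y,0)$. Given $b\in\mathbb R^V$, the **residual** of $x$ is
$$r_x=b-xM.$$
Raising $x(u)$ is a push: it removes residual from $u$ and sends it along row $u$ of $P$. A vector $x\ge0$ is

* **feasible** if $r_x\le0$;
* **legal** if $r_x\ge0$ on $\operatorname{supp}x$.

Exactly one vector $x^*$ is both feasible and legal (Lemma 5). Finding it is the linear complementarity problem for $M$, also called the obstacle problem.

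Let $d(v)$ be the number of nonzeros in row $v$ of $P$, or 1 if there are none, and let $\mathrm{vol}(S)=\sum_{v\in S}d(v)$. An algorithm receives the list $\{v:b(v)>0\}$. It can read $b(v)$ and $d(v)$ in constant time, and row $v$ in time $O(d(v))$. Arithmetic operations have unit cost. We write
$$\hat O(N)=N\cdot2^{O(\sqrt{\log N\,\log L})}L^{O(1)},\qquad L=\log_2(2N\kappa),$$
with $N$ replaced by 2 if it is smaller. For every fixed $\eta\in(0,1)$ this is $O(N^{1+\eta}\log^{O(1/\eta)}(2\kappa))$. It is $N^{1+o(1)}$ whenever $\log\kappa\le N^{o(1)}$.

**Theorem 1.** Let $N=\mathrm{vol}(\operatorname{supp}x^*)$. Given $\tau>0$, but not $N$, a Las Vegas algorithm finds a legal $x$ with $r_x\le\tau$ in expected time
$$\hat O(N)\cdot\log(2+\|b^+\|_\infty/\tau).$$
The output satisfies $x\le x^*\le x+N\kappa\tau$. The algorithm reads only rows indexed by $\operatorname{supp}x^*$.

### Consequences

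All running times below are expectations, and $\kappa=1/\alpha$.

**Theorem 2 (push).** On every weighted directed graph, the following hold.

(a) A forward pair of precision $\theta$, in which $\operatorname{supp}p$ has out-volume at most $2/\theta$, can be found in time $\hat O(1/\theta)$.

(b) Let $N_t(\theta)$ be the smallest in-volume of $\operatorname{supp}p$ over all reverse pairs for $t$ of precision $\theta$. A reverse pair of precision $\theta+\tau$ can be found in time $\hat O(N_t(\theta))\log(2+1/\tau)$. If the graph is unweighted and Eulerian, then $N_t(\theta)\le d(t)/\theta$.

Every sequence of reverse pushes that reaches precision $\theta$ costs at least $N_t(\theta)$. So (b) almost matches the best push schedule on every instance.

Next, let $C_s(\varepsilon)$ be the smallest out-volume of a set that contains the entire walk from $s$ with probability at least $1-\varepsilon$.

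**Theorem 3 (PPR vectors).** Let $0<\varepsilon<1/2$. On every weighted directed graph, a vector $p$ with $\|p-\pi_s\|_1\le2\varepsilon$ can be found, with certainty, in time $\hat O(C_s(\varepsilon))\log(1/\varepsilon)$.

Conversely, let $\alpha\le1/2$. Consider any algorithm that explores from $s$ by out-degree and out-neighbor queries, is not told the graph's size, and always has $\ell_1$ error at most $\varepsilon/4$. It makes at least $C_s(\varepsilon)/2$ queries on every unweighted instance.

**Theorem 4 (single pairs).** Let $\varepsilon,\delta\in(0,1)$. On an unweighted Eulerian digraph, any $\pi_s(t)$ can be estimated within $\varepsilon\max\{\pi_s(t),\delta\}$, with probability at least $2/3$, in time
$$\hat O\Big(\frac1\varepsilon\sqrt{\frac{d(t)}{\alpha\delta}}\Big).$$
Conversely, let $\varepsilon=1/3$, $\alpha\le1/2$ and $\delta\le2^{-11}\alpha/d(t)$. Every algorithm that explores from $s$ and $t$ by degree, in-neighbor and out-neighbor queries needs $\Omega(\sqrt{d(t)/(\alpha\delta)})$ expected queries in the worst case.

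For undirected graphs, the upper bound in Theorem 4 also follows from [1] and [10].

Theorem 1 further solves $\ell_1$-regularized PageRank in time $\hat O(\mathrm{vol}(S^*))$, and discounted optimal stopping on any chain with $m$ transitions in time $\hat O(m)$. Both have logarithmic dependence on the accuracy (Section 5.4).

### Method

One linear solve can push almost all the excess residual out of the explored set. We call this a *flush*. A flush may discover only one new vertex, so we alternate flushes with recursive calls of smaller volume, in which each vertex may retain some residual. This outline is shared with [10], where the retained amounts are multiples of the degrees and the analysis uses conservation of mass. For a general M-matrix, and already for reverse push, the algorithm knows no conserved mass.

There are two new ingredients.

1. An *overlap lemma* shows that residuals separated by flushes are almost disjoint. It needs no symmetry. Its proof applies the logarithmic potential of splay trees [15] to exit times.
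2. The algorithm *learns* how much each vertex should retain, by doubling the allowance wherever a recursive call runs out of budget. The weighting under which mass cannot increase then appears only in the analysis.

## 2. Legal vectors and flushes

For a legal $x$, define the **active set**
$$A_b(x)=\operatorname{supp}x\cup\{v:r_x(v)>0\}.$$
We omit $b$ when it is clear. Note that $r_x\ge0$ on $A(x)$. The next lemma collects standard least-element facts (compare [16]).

**Lemma 5.**

(a) There is a least feasible vector $x^*$, and it is legal.

(b) Every legal $x$ satisfies $x\le x^*\le x+r_x^+G$ and $A(x)\subseteq\operatorname{supp}x^*$.

(c) If $x\le x'$ are both legal, then
$$A(x)\subseteq A(x'),\qquad r_{x'}^+\le r_x^+-(x'-x)M,\qquad r_{x'}\le r_x^+G.$$

(d) Let $x$ be legal for $b$, let $c>0$ be a vector, and let $y$ be legal for $b'=r_x-c$. Then $x+y$ is legal for $b$, and $r_{x+y}\ge c$ on $A_{b'}(y)$. In particular, $A_{b'}(y)\subseteq A_b(x+y)$.

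*Proof.* The map $\Phi(x)=(b+xP)^+$ is monotone. A vector $x\ge0$ is feasible iff $x\ge\Phi(x)$, and legal iff $x\le\Phi(x)$.

(a) The vector $b^+G$ is feasible. Let $x^*$ be the entrywise infimum of all feasible vectors. Monotonicity gives $x^*\ge\Phi(x^*)$. Then $\Phi(x^*)$ is feasible too, so $x^*=\Phi(x^*)$.

(b) We have $(x-x^*)^+\le(\Phi(x)-\Phi(x^*))^+\le(x-x^*)^+P$. Since $P^i\to0$, iterating gives $x\le x^*$. The vector $x+r_x^+G$ has residual $r_x-r_x^+\le0$, so it is at least $x^*$. If $r_x(v)>0$, then $x^*(v)\ge\Phi(x)(v)>0$.

(c) Put $z=x'-x$. On $\operatorname{supp}z$ we have $r_{x'}^+=r_{x'}=r_x-zM$. Elsewhere $r_{x'}=r_x+zP\ge r_x$. These give the first two claims. By (b), $z\le r_x^+G$, so $r_{x'}\le r_x^++zP\le r_x^+(I+GP)=r_x^+G$.

(d) The residual of $y$ for $b'$ is $r_{x+y}-c$, and it is nonnegative on $A_{b'}(y)$. Off $\operatorname{supp}y$ we have $r_{x+y}\ge r_x$. ∎

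We use one external result: the M-matrix solver of [13, Theorem 2], run with the nearly-linear-time solver of [14].

**Solver.** Let $P'\ge0$ be an $n\times n$ matrix of spectral radius less than 1. Suppose all row and column sums of $(I-P')^{-1}$ are at most $T$. Given a vector $\beta$ and $\xi\in(0,1/2)$, one can find, with probability at least $1/2$, a vector $\tilde z$ with $\|\beta-\tilde z(I-P')\|_2\le\xi\|\beta\|_2$. The time is $(n+\mathrm{nnz}(P'))\operatorname{polylog}(nT/\xi)$.

One multiplication checks this guarantee, so we repeat the solver until it succeeds. This is the only randomness in Theorem 1.

Fix an integer $K\ge2$, and put
$$T=K\kappa,\qquad\Lambda=\ln(1+T).$$
For a set $S$, let $P_S$ and $M_S$ be the principal submatrices, and let $G_S=M_S^{-1}$. The entries of $G_S$ lie in $[0,\kappa]$. So if $|S|\le K$, its row and column sums are at most $T$.

**Lemma 6 (flush).** Let $x$ be legal, with $S=A(x)$ satisfying $\mathrm{vol}(S)\le K$ and with $\sigma=\|r_x^+\|_\infty>0$. In expected time $O(\mathrm{vol}(S)\Lambda^{O(1)})$ one can find a legal $x'\ge x$ such that
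$$\operatorname{supp}(x'-x)\subseteq S\qquad\text{and}\qquad r_{x'}\le\zeta:=\frac{\sigma}{10\Lambda KT}\ \text{ on }S.$$

We call any such $x'$ a **flush** of $x$.

*Proof.* Let $\nu=r_x|_S\ge0$ and $\eta=\zeta/(2T)$. Apply the solver to $\beta=\nu-\eta\mathbf1$ with $\xi=\eta/(\sqrt K\sigma)$. Since $\|\beta\|_2\le\sqrt K\sigma$, the result satisfies
$$\nu-2\eta\mathbf1\le\tilde zM_S\le\nu.$$
Put $z=\tilde z^+$ and $x'=x+z$.

We have $\tilde z\le\nu+\tilde zP_S\le\nu+zP_S$. The right side is nonnegative, so $z\le\nu+zP_S$. Thus $r_{x'}\ge0$ on $S$, and $x'$ is legal.

Let $z^*=\nu G_S\ge0$. Multiplying the displayed inequalities by $G_S$ gives $z^*-\zeta\mathbf1\le\tilde z\le z^*$. Hence $0\le z^*-z\le\zeta$. On $S$ we conclude that $r_{x'}=(z^*-z)M_S\le z^*-z\le\zeta$. ∎

## 3. The overlap lemma

Fix a set $U$ with $|U|\le K$. In this section, all vectors $x$ are legal for the same $b$ and have $A(x)\subseteq U$.

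Let $\omega=G_U\mathbf1$, a column vector on $U$. Then $1\le\omega\le T$ and $P_U\omega=\omega-\mathbf1$. Define the **mass**
$$\Psi(x)=\sum_{v\in U}r_x^+(v)\,\omega(v).$$
It satisfies
$$\|r_x^+\|_\infty\le\Psi(x)\le KT\|r_x^+\|_\infty.\tag{1}$$

Rescale by setting $Q(u,v)=P(u,v)\omega(v)/\omega(u)$ for $u,v\in U$. Row $u$ of $Q$ sums to $1-1/\omega(u)\le1-1/T$. Put $\nu_x(v)=r_x^+(v)\omega(v)$.

If $x\le x'$, Lemma 5(c) gives $\nu_{x'}\le\nu_x-z(I-Q)$, where $z(v)=(x'(v)-x(v))\omega(v)\ge0$. Therefore, for every column vector $F\ge0$,
$$QF\le F\text{ on }\operatorname{supp}(x'-x)\quad\Longrightarrow\quad\nu_{x'}F\le\nu_xF.\tag{2}$$
Taking $F=\mathbf1$ shows that mass never increases: $\Psi(x')\le\Psi(x)$.

**Lemma 7 (overlap).** Let $x_1\le x_1'\le x_2\le x_2'\le\dots\le x_n$, where $x_i'$ is a flush of $x_i$ for each $i<n$. Then
$$\sum_{i=1}^n\Psi(x_i)\le7\Lambda\sum_{v\in U}\omega(v)\max_i r_{x_i}^+(v).$$

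*Proof.* Write $S_i=A(x_i)$, $\nu_i=\nu_{x_i}$, $\mu_i=\nu_{x_i'}$ and $\Psi_i=\Psi(x_i)$. The sets $S_i$ increase, and $\nu_i$ is supported on $S_i$. By the definition of a flush and (1),
$$\sum_{v\in S_i}\mu_i(v)\le\frac{\Psi_i}{10\Lambda}.\tag{3}$$

Let $f_i=(I-Q_{S_i})^{-1}\mathbf1$, extended by zero outside $S_i$. This is the expected time until the chain $Q$ dies or leaves $S_i$. On $S_i$ we have $f_i=\mathbf1+Qf_i$ and $1\le f_i\le T$. Also $f_i\le f_{i+1}$.

Set $f_{n+1}=f_n$ and $g_i=f_{i+1}-f_i\ge0$. Then $Qg_i=g_i$ on $S_i$, and $g_i=f_{i+1}$ outside $S_i$.

Let $\varphi(t)=\ln(1+t)$, applied entrywise. It is concave and increasing, and $\varphi(0)=0$. Since $Q$ is substochastic, Jensen's inequality gives $Q\varphi(F)\le\varphi(QF)$ for all $F\ge0$. Hence, for $i<n$,
$$Q\varphi(g_i)\le\varphi(g_i)\ \text{ on }S_i,\qquad Q\varphi(f_{i+1})\le\varphi(f_{i+1})\ \text{ on }S_{i+1}.$$

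Define $a_i=\nu_i\varphi(f_i)$ for $i\le n$, and $a_{n+1}=0$. For $i<n$, the vector $x_{i+1}-x_i'$ is supported on $S_{i+1}$, and $x_i'-x_i$ is supported on $S_i$. Apply (2), then (3) with $\varphi(f_{i+1})\le\Lambda$, and then (2) again:
$$a_{i+1}\le\mu_i\varphi(f_{i+1})\le\mu_i\varphi(g_i)+\frac{\Psi_i}{10}\le\nu_i\varphi(g_i)+\frac{\Psi_i}{10}.\tag{4}$$
The inequality between the two ends of (4) is trivial for $i=n$.

For numbers $f\ge1$ and $g\ge0$,
$$1+f+g\ge\tfrac23\big((1+f)+(1+g)\big)\ge\tfrac43\sqrt{(1+f)(1+g)}.$$
Taking logarithms, we obtain on $S_i$
$$\varphi(f_{i+1})-\varphi(f_i)\ge\ln\tfrac43+\tfrac12\big(\varphi(g_i)-\varphi(f_i)\big).$$
Multiply by $\nu_i$ and use (4). Since $\ln\frac43-\frac1{20}>0.23$,
$$\nu_i\big(\varphi(f_{i+1})-\varphi(f_i)\big)\ge0.23\,\Psi_i+\tfrac12(a_{i+1}-a_i).\tag{5}$$

Let $\bar\nu=\max_i\nu_i$, taken entrywise. At each vertex, the increments $\varphi(f_{i+1})-\varphi(f_i)$ are nonnegative and sum to at most $\Lambda$. So the left sides of (5) sum to at most $\Lambda\|\bar\nu\|_1$. The right sides sum to $0.23\sum_i\Psi_i-a_1/2$, and $a_1\le\Lambda\|\bar\nu\|_1$. Therefore $0.23\sum_i\Psi_i\le1.5\Lambda\|\bar\nu\|_1$, which proves the lemma. ∎

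## 4. Proof of Theorem 1

Let $K=B^h$ for integers $B\ge2$ and $h\ge1$, to be chosen later. Put
$$J=1+\lceil\log_2(KT^2)\rceil,\qquad R=BJ+\lceil28\Lambda(BJ+1)\rceil=O(B\Lambda^2).$$
The procedure below takes a volume budget $k\in\{1,B,\dots,B^h\}$.

**Solve$(b,\tau,k)$**

*Exit rule.* At the start, and after every change to $x$, return $x$ if $\mathrm{vol}(A_b(x))\ge k$ or $r_x\le\tau$.

Start with $x=0$, and repeat the following **phase** until the exit rule applies.

1. Let $c_0=\|r_x^+\|_\infty/(KT)$. Give every vertex the capacity $c(v)=c_0$.
2. Perform $R$ **rounds**, each consisting of three steps.
   * (i) Let $b'=r_x-c$. Compute $y=\mathrm{Solve}(b',c_0,k/B)$ and $Y=A_{b'}(y)$. Set $x\leftarrow x+y$.
   * (ii) If $\mathrm{vol}(Y)\ge k/B$, call the round **full** and double $c(v)$ for every $v\in Y$.
   * (iii) Replace $x$ by a flush of $x$.

**Lemma 8.** Every call terminates and returns a legal vector whose support has volume at most $2k$. A call that does not exit at the start begins at most $\lceil\log_2(KT\|b^+\|_\infty/\tau)\rceil$ phases. In each recursive call it makes, $\|(b')^+\|_\infty/c_0\le KT^2$.

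*Proof.* We use induction on $k$. For $k=1$ the exit rule applies at once, since either $A(0)$ is nonempty or $b\le0$.

Let $k>1$. By induction and Lemmas 5(d) and 6, the vector $x$ only increases and stays legal. The exit rule ensures that Lemma 6 applies in step (iii). Before each update the active set has volume less than $k$, and each $y$ has support volume at most $2k/B\le k$. This proves the support bound.

Let $\sigma=KTc_0$ be the value of $\|r_x^+\|_\infty$ at the start of a phase. At that time $r_x^+$ has fewer than $K$ nonzero entries. By the last inequality of Lemma 5(c), throughout the phase
$$r_x\le K\kappa\sigma=KT^2c_0.\tag{6}$$
This proves the claim about recursive calls.

Now suppose that $\lceil\log_2(KT\|b^+\|_\infty/\tau)\rceil$ phases finish without an exit. Let $U$ be the active set at the end of the last of them. Then $\mathrm{vol}(U)<k\le K$, and $U$ contains all earlier active sets. Define $\omega$ and $\Psi$ from this $U$ as in Section 3. We show that each phase halves $\Psi$.

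Fix a phase, and let $\Psi_{\rm start}$ and $\Psi_{\rm end}$ be its initial and final masses. By Lemma 5(d), just after step (i) of each round,
$$Y\subseteq U\qquad\text{and}\qquad r_x\ge c\ \text{ on }Y.\tag{7}$$

*There are few full rounds.* By (6) and (7), a capacity is doubled only when it is at most $KT^2c_0$. So each capacity is doubled at most $J$ times. Every full round doubles the capacities on a subset of $U$ of volume at least $k/B$. As $\mathrm{vol}(U)<k$, there are at most $BJ$ full rounds.

*The total capacity stays small.* Initially
$$\sum_{v\in U}c(v)\omega(v)\le KTc_0=\sigma\le\Psi_{\rm start}.$$
By (7), a full round increases this sum by $\sum_{v\in Y}c(v)\omega(v)\le\Psi(x)\le\Psi_{\rm start}$. So the final capacities $\bar c$ satisfy
$$\sum_{v\in U}\bar c(v)\omega(v)\le(BJ+1)\Psi_{\rm start}.\tag{8}$$

*The other rounds reduce the mass.* In a round that is not full, the recursive call exited because its residual was at most $c_0$. Hence, just after step (i),
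$$r_x\le c+c_0\le2\bar c.$$
Let $x_1,\dots,x_n$ be the values of $x$ at these moments. There are $n\ge R-BJ\ge28\Lambda(BJ+1)$ of them. Each is followed by a flush, so Lemma 7 and (8) give
$$n\Psi_{\rm end}\le\sum_{i=1}^n\Psi(x_i)\le14\Lambda(BJ+1)\Psi_{\rm start}.$$
Thus $\Psi_{\rm end}\le\Psi_{\rm start}/2$.

By (1), the mass at the start of the call is at most $KT\|b^+\|_\infty$. After the assumed number of phases we therefore have $\|r_x^+\|_\infty\le\Psi(x)\le\tau$. The exit rule would have applied, a contradiction. ∎

**Cost of a round.** A call stores $x$, $xM$, its active set and the capacities that differ from $c_0$ in search trees of size $O(k)$. It passes $b'$ implicitly, together with the list $\{v:b'(v)>0\}\subseteq A(x)$. Reading an entry of $b'$ passes through at most $h$ levels and costs $O(h\log K)$. We charge the initial exit test of a recursive call to its parent.

Adding $y$, computing $Y$ and testing the exit rule take $O(k)$ lookups and updates. With Lemma 6, a round therefore has expected cost $O(k\Lambda^{O(1)})$, apart from its recursive call.

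**Cost of a call.** By Lemma 8, a recursive call has $O(\Lambda)$ phases, and so $O(B\Lambda^3)$ rounds. Let $t_j$ bound the expected cost of a recursive call with budget $B^j$. For an absolute constant $C$,
$$t_0\le C,\qquad t_j\le CB\Lambda^3\big(t_{j-1}+B^j\Lambda^C\big).$$
Dividing by $B^j$ and iterating gives $t_j\le B^{j+1}(2\Lambda)^{O(j)}$ for $j\ge1$. Accounting for the number of top-level phases, $\mathrm{Solve}(b,\tau,K)$ costs
$$KB\,(2\Lambda)^{O(h)}\log(2+\|b^+\|_\infty/\tau),\tag{9}$$
plus $O(N)$ to scan the input list.

**Choice of parameters.** For $i=1,2,\dots$, put
$$L_i=\log_2(2^{i+1}\kappa),\qquad h=\Big\lceil\sqrt{i/\log_2L_i}\,\Big\rceil,\qquad B=\lceil2^{i/h}\rceil,\qquad K=B^h.$$
Run $\mathrm{Solve}(b,\tau,K)$, and stop as soon as the output satisfies $r_x\le\tau$.

Here $2^i\le K\le2^{i+h}$ and $\Lambda=O(L_i)$. So (9) is $\hat O(2^i)\log(2+\|b^+\|_\infty/\tau)$. By Lemma 5(b), every top-level active set has volume at most $N$. Hence the run succeeds once $2^i>N$. Summing over $i$ gives the stated time.

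Lemma 5(b) also gives $x\le x^*\le x+r_x^+G\le x+N\kappa\tau$. Finally, a call reads only rows in its own active set. By Lemma 5(b)–(d), all these sets lie in $\operatorname{supp}x^*$. This proves Theorem 1. ∎

## 5. Applications

### 5.1 Proof of Theorem 2

**(a)** Take $P=(1-\alpha)W$, $b=e_s-\lambda d$ and $\tau=\lambda$, where $d=d^{\rm out}$ and $\lambda>0$. For a legal $x$, put
$$p=\alpha x,\qquad\rho=e_s-xM=r_x+\lambda d.$$
On $\operatorname{supp}x$ we have $\rho\ge\lambda d$. Elsewhere $\rho=e_s+xP\ge0$. Moreover $\pi_s=\alpha e_sG=p+\alpha\rho G$. So $(p,\rho)$ is a forward pair, and
$$\|\pi_s-p\|_1=\|\rho\|_1\le1.\tag{10}$$
Applying this to $x^*$ gives $\mathrm{vol}(\operatorname{supp}x^*)\le1/\lambda$. The output of Theorem 1 has $\rho\le2\lambda d$. Take $\lambda=\theta/2$.

**(b)** Take $P=(1-\alpha)W^{\mathsf T}$ and $b=e_t-\theta\mathbf1$. Volume is now in-volume, and $\alpha G(v,s)=\pi_s(v)$. With $p=\alpha x$, the identity defining a reverse pair is equivalent to
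$$\rho=e_t-xM=r_x+\theta\mathbf1.$$
As in (a), every legal $x$ gives $\rho\ge0$, and hence a reverse pair. In particular, $x^*$ gives one of precision $\theta$.

Conversely, every reverse pair of precision $\theta$ gives a feasible vector $p/\alpha$, which is at least $x^*$. Thus $N_t(\theta)=\mathrm{vol}(\operatorname{supp}x^*)$, and Theorem 1 gives the time bound.

On an unweighted Eulerian graph, $Pd^{\mathsf T}=(1-\alpha)d^{\mathsf T}$. So
$$\sum_v\rho(v)d(v)=d(t)-\alpha\sum_vx(v)d(v)\le d(t).$$
For $x=x^*$ we have $\rho\ge0$, and $\rho=\theta$ on $\operatorname{supp}x^*$. Hence $N_t(\theta)\le d(t)/\theta$. ∎

### 5.2 Proof of Theorem 3

**Upper bound.** For $j=1,2,4,\dots$, run the algorithm of Section 5.1(a) with $\lambda=\varepsilon/(2j)$. Stop when $\|\rho\|_1\le2\varepsilon$. By (10), the output is correct.

Let $S$ attain $C=C_s(\varepsilon)$. Let $q(v)$ be the probability that the terminating walk from $v$ is ever outside $S$, viewed as a column vector. Then $q=1$ outside $S$ and $q=Pq$ on $S$, so $Mq\ge0$. For every legal $x$,
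$$\sum_{v\notin S}\rho(v)\le\rho q=q(s)-xMq\le\varepsilon.$$

For $x^*$, this gives $\mathrm{vol}(\operatorname{supp}x^*)\le C+\varepsilon/\lambda=C+2j$. For the computed $x$, it gives
$$\|\rho\|_1\le2\lambda C+\varepsilon=\varepsilon C/j+\varepsilon.$$
So we stop with $j<2C$, and every run has $N\le5C$. Theorem 1 gives the time bound.

**Lower bound.** Fix a terminating run of the algorithm on the given graph. Let $\beta$ be the probability that the walk from $s$ traverses an edge that this run did not read.

Redirect every unread edge to its own new absorbing vertex. Do this twice, using disjoint sets of new vertices. The run is identical on the two resulting graphs, while their PPR vectors are at $\ell_1$ distance $2\beta$. Hence $\beta\le\varepsilon/4$.

Let $S$ consist of the vertices at least half of whose out-edges were read. When the walk is first outside $S$, its next move uses an unread edge with probability at least $(1-\alpha)/2\ge1/4$. So the walk is ever outside $S$ with probability at most $4\beta\le\varepsilon$. The run therefore read at least $\mathrm{vol}(S)/2\ge C_s(\varepsilon)/2$ edges. ∎

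### 5.3 Proof of Theorem 4

**Upper bound.** We use the estimator of [1]. Put
$$Z=\frac1\varepsilon\sqrt{\frac{d(t)}{\alpha\delta}},\qquad\theta=\frac{d(t)}{2Z}.$$
Theorem 2(b), with $\tau=\theta$, gives a reverse pair of precision $2\theta$ in time $\hat O(Z)$. If $2\theta\le\varepsilon\delta$, return $p(s)$, whose error is at most $2\theta$.

Otherwise, sample $w=\lceil6\theta/(\varepsilon^2\delta)\rceil$ walks from $s$. Return $p(s)$ plus the average of $\rho$ at their endpoints. This estimate is unbiased, and its variance is at most
$$2\theta\,\pi_s(t)/w\le\varepsilon^2\delta\,\pi_s(t)/3.$$
Chebyshev's inequality gives the accuracy claim. The walks take expected time $O(w/\alpha)=O(Z)$.

**Lower bound.** Write $d=d(t)$, and put
$$\ell=\lceil1/\alpha\rceil,\qquad q=\Big\lfloor\sqrt{2^{-11}\alpha d/\delta}\Big\rfloor\ge d.$$
Construct a graph $H_0$ from three parts:

* $q$ directed cycles of length $2\ell+1$ that share only the vertex $s$;
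* $q$ further such cycles that share only a vertex $u$;
* $d$ further vertices, each joined to both $u$ and $t$ by edges in both directions.

This graph is Eulerian, and $\pi_s(t)=0$.

To form $H_1$, choose uniformly one cycle through $s$ and one through $u$, and exchange the heads of their middle edges. All degrees are unchanged. Since $2\ell+3\le4.5/\alpha$ and $(1-\alpha)^{1/\alpha}\ge1/4$, in $H_1$ we have
$$\pi_s(t)\ge\alpha(1-\alpha)^{2\ell+3}\cdot\frac1q\cdot\frac d{q+d}\cdot\frac12\ge\frac{2^{-11}\alpha d}{q^2}\ge\delta.$$
A correct output is at most $\delta/3$ on $H_0$ and at least $2\delta/3$ on $H_1$. So runs on the two graphs with the same random bits must differ with probability at least $1/3$. They can differ only if the run on $H_0$ reads one of the two chosen middle edges.

Reading a middle edge of $H_0$ requires at least $\ell$ queries along its cycle. If the algorithm makes $X$ expected queries on $H_0$, it reads at most $X/\ell$ middle edges in expectation. Each is chosen with probability $1/q$, independently of that run. Thus $X/(\ell q)\ge1/3$, and $X=\Omega(\sqrt{d/(\alpha\delta)})$. ∎

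### 5.4 Regularized PageRank and optimal stopping

**Regularized PageRank.** Consider an unweighted undirected graph with degree matrix $D$ and adjacency matrix $E$. The $\ell_1$-regularized PageRank problem [6, 8] is to minimize, over column vectors $y\ge0$,
$$\tfrac12y^{\mathsf T}(D-(1-\alpha)E)y-\alpha y(s)+\alpha\lambda\|Dy\|_1.$$
Substitute $y=\alpha D^{-1}x^{\mathsf T}$. The gradient is then $-\alpha r_x^{\mathsf T}$ for the instance of Section 5.1(a). So the optimality conditions say exactly that $x$ is feasible and legal. Theorem 1 computes the minimizer to entrywise error $\xi$ in time $\hat O(\mathrm{vol}(S^*))\log(2+1/\xi)$. Indeed, $\tau=\xi$ suffices: since $\alpha dG=d$, Lemma 5(b) gives $0\le\alpha(x^*-x)\le\xi d$.

**Optimal stopping.** Consider a chain $W$ with $m$ transitions, discount factor $1-\alpha$, running reward $a$ and stopping reward $g$. Its value function is the solution of
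$$f=\max\{g,\ a+(1-\alpha)Wf\}.$$
Take $P=(1-\alpha)W^{\mathsf T}$ and $b=(a+(1-\alpha)Wg-g)^{\mathsf T}$. Then $x=(f-g)^{\mathsf T}$ satisfies $x=(b+xP)^+$, so $x=x^*$. Here $N\le2m$. With $\tau=\alpha\xi/(2m)$, Theorem 1 computes $f$ to entrywise error $\xi$ in time $\hat O(m)\log(2+\|b^+\|_\infty/\xi)$. We know of no earlier almost-linear bound for general nonreversible chains.

## 6. What remains open

The overhead in Theorem 1 is subpolynomial, because each level of recursion loses a polylogarithmic factor. The question in [8] of a polylogarithmic overhead is not settled here. We also do not determine the optimal dependence on $\alpha$ for single-pair estimation on non-Eulerian digraphs.
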